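# Rigid metric ultraproducts of symmetric groups and II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, after adding $\aleph_2$ Cohen reals to $L$, there is a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$ for which every automorphism of the universal sofic group $\prod_{\mathcal U}\mathrm{Sym}(n)$ is inner. For the same ultrafilter, every isomorphism between tracial ultraproducts of separable McDuff factors is induced by maps between the coordinates. Every automorphism of the ultrapower $R^{\mathcal U}$ of the hyperfinite II₁ factor is induced by isomorphisms between corners of $R$ whose traces tend to $1$. As a corollary, a separable II₁ factor $N$ satisfies $N^{\mathcal U}\simeq R^{\mathcal U}$ only if $N\simeq R$.

## 1. Introduction

Let $\mathcal U$ be a nonprincipal ultrafilter on $\mathbb N$, and let $X_n$ ($n\in\mathbb N$) be metric spaces of uniformly bounded diameter. The *metric ultraproduct* $\prod_{\mathcal U}X_n$ is the quotient of $\prod X_n$ by the pseudometric $\lim_{\mathcal U}d(x_n,y_n)$. Finite symmetric groups with the normalized Hamming metric give the *universal sofic groups*. Unit balls of II₁ factors with the norm $\|x\|_2=\tau(x^*x)^{1/2}$ give the unit ball of the *tracial ultraproduct*.

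**Definition 1.1.** A subset of $\prod_{\mathcal U}X_n$ is *internal* if it has the form $[S_n]=\{[x_n]:x_n\in S_n\}$, and *hyperfinite* if the $S_n$ can be taken finite. A map is *internal* if its graph is. Equivalently, it has a *lift*, that is, a sequence of maps $\varphi_n$ such that it sends $[x_n]$ to $[\varphi_n(x_n)]$.

Under the Continuum Hypothesis (CH), universal sofic groups and ultraproducts of separable II₁ factors are saturated. They then have $2^{\aleph_1}$ automorphisms, of which only $\aleph_1$ are internal. This leaves the following problem.

**Question.** Is it consistent that some universal sofic group has only inner automorphisms? Is it consistent that, for some $\mathcal U$, all automorphisms of $R^{\mathcal U}$ are internal?

See [Pa, CL] for the sofic problem and [FGVV] for the general rigidity question. Păunescu [Pa] proved that automorphisms of the universal sofic group preserve conjugacy classes.

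For classical ultraproducts, Shelah [Sh1, Sh2] forced ultrafilters for which isomorphisms between ultraproducts of suitable countable structures are internal. Lücke and Thomas [LT] used his work to treat classical ultraproducts of finite symmetric groups. The metric ultraproduct is a quotient of the classical one, and these results do not control its automorphisms.

For reduced products over the Fréchet filter, rigidity follows from forcing axioms. This was shown by McKenney [Mc] for UHF algebras and by De Bondt and Thom [DT] for symmetric groups. Those arguments depend on the filter being Borel.

To our knowledge both parts of the question have remained open. We answer them positively, using a combinatorial property of ultrafilters which we call *decoding* (Definition 2.1).

**Theorem 1.2.** *In the extension of $L$ by $\aleph_2$ Cohen reals there is a decoding ultrafilter.*

**Theorem 1.3.** *Let $\mathcal U$ be decoding, let $k_n,k'_n\to\infty$ along $\mathcal U$, and let*
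$$\Phi:\prod\nolimits_{\mathcal U}\mathrm{Sym}(k_n)\to\prod\nolimits_{\mathcal U}\mathrm{Sym}(k'_n)$$
*be an isomorphism of abstract groups. Then $\lim_{\mathcal U}k'_n/k_n=1$. Once the groups are identified by adding or deleting $o(k_n)$ points, $\Phi$ is inner.*

Recall that a II₁ factor $M$ is *McDuff* if $M\simeq M\bar\otimes R$.

**Theorem 1.4.** *Let $\mathcal U$ be decoding, and let $M_n,N_n$ be separable II₁ factors, with each $M_n$ McDuff. Then every isomorphism $\prod_{\mathcal U}M_n\to\prod_{\mathcal U}N_n$ is internal on the unit ball.*

**Corollary 1.5.** *Let $\mathcal U$ be decoding, let $N_n$ be separable II₁ factors, and let $\Phi:R^{\mathcal U}\to\prod_{\mathcal U}N_n$ be an isomorphism. Then for $\mathcal U$-almost all $n$ there are projections $p_n,q_n$ and isomorphisms $\alpha_n:p_nRp_n\to q_nN_nq_n$ such that*
$$\lim_{\mathcal U}\tau(p_n)=\lim_{\mathcal U}\tau(q_n)=1,\qquad \Phi([x_n])=[\alpha_n(p_nx_np_n)].$$
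*In particular, $N_n\simeq R$ for $\mathcal U$-almost all $n$.*

The corners are necessary (Remark 3.5). Under CH, by contrast, continuum many nonisomorphic separable factors have ultrapower $R^{\mathcal U}$ [FHS].

The plan of the proof comes from [Mc]. One stratifies the quotient by products of finite pieces indexed by $\mathbb N^{\mathbb N}$, lifts the isomorphism on each stratum, and amalgamates the resulting coherent family. Dimension-free Ulam stability then makes lifts algebraic. The strategy of building an ultrafilter along a sequence of Cohen extensions, using diamond and omitting types, is Shelah's. The main additional task in the metric setting is to recover the structure from uniformly discrete subgroups. For factors we do this with random words, and for symmetric groups with short probabilistically checkable proofs.

Section 2 collects background. In Section 3 we show, in ZFC, that internal isomorphisms have the algebraic forms stated above. Section 4 proves Theorem 1.2. Section 5 produces lifts on hyperfinite sets and proves Theorem 1.3. In Section 6 we amalgamate coherent families and obtain Theorem 1.4 and Corollary 1.5.

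## 2. Preliminaries

### 2.1. Set theory

Write ${}^*\mathbb N=\mathbb N^{\mathbb N}/\mathcal U$. We use countable saturation freely: countably many internal sets with the finite intersection property have a common point. A *$\Pi$-set* is a countable intersection of internal sets. Saturation has the following consequences in powers of ${}^*\mathbb N$.

- Countable sets are bounded.
- Disjoint $\Pi$-sets are separated by an internal set.
- A countable cover of a $\Pi$-set by internal sets has a finite subcover.
- A function with internal domain whose graph is a $\Pi$-set is internal.

Binary expansion makes $\mathbb N$ a vector space over $\mathbb F_2$, with addition $\oplus$ and pairing $\langle u,a\rangle=\sum u_ia_i \bmod 2$. Let $V_d=[0,2^d)$. We use the same notation in ${}^*\mathbb N$.

A *thin graph* is a sequence $y=(y_n)$ of loopless graphs on $\mathbb N$ such that, for some $r\in\mathbb N$, no $y_n$ has an $r$-clique. We use the same term for its ultraproduct. (These are the complements of the thick relations of model theory.) Internal bipartite graphs are thin, and finite unions of thin graphs are thin by Ramsey's theorem.

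**Definition 2.1.** A set $\mathcal T\subseteq({}^*\mathbb N)^3$ is *wild* if, for all thin graphs $y^k$ and internal functions $F^k$ ($k\in\mathbb N$), some $(b,b',a)\in\mathcal T$ satisfies
$$(b,b')\notin y^k\quad\text{and}\quad a\ne F^k(b,b')\qquad\text{for all }k.$$
The ultrafilter $\mathcal U$ is *decoding* if for every wild $\mathcal T$ there is $u\in{}^*\mathbb N$ such that no thin graph contains
$$\{(b,b'): b,b'<u\text{ and }\langle u,a\rangle=1\text{ for some }a\text{ with }(b,b',a)\in\mathcal T\}.$$

The next lemma is a form of list decoding for the Hadamard code. A *submeasure* is a monotone, subadditive function vanishing at $\emptyset$.

**Lemma 2.2.** *For every $\delta>0$ there are $\eta>0$ and $m\in\mathbb N$ with the following property. Let $\mu$ be a submeasure on $\Omega$, let $\pi:\Omega\to\mathbb N$, and let $V\subseteq\mathbb N$ be a subspace. Suppose*
$$\mu\{\omega:\langle\pi(\omega),a_i\rangle=0\text{ for all }i\le s\}\le 2^{-s}$$
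*whenever $a_1,\dots,a_s\in V$ are independent. If $\mu(Z)\ge\delta$ and $c:Z\to\mathbb F_2$, then at most $m$ vectors $a\in V$ satisfy $\mu\{\omega\in Z:\langle\pi(\omega),a\rangle\ne c(\omega)\}\le\eta$.*

*Proof.* Choose $s$ with $2^{-s}<\delta/2$, and put $\eta=\delta/(4s)$ and $m=2^s$. If there were more than $m$ such vectors, their differences would include $s$ independent vectors. Each of these pairs to zero with $\pi$ on $Z$, outside a set of submeasure at most $2\eta$. Hence $\mu(Z)\le2^{-s}+2s\eta<\delta$. ∎

The hypothesis holds for upper density $\bar d$ on $\mathbb N$, with $\pi=\mathrm{id}$ and $V=\mathbb N$. With $V=V_d$, it holds for the uniform measures on $V_d$ (with $\pi=\mathrm{id}$) and on $V_d^2$ (with $\pi=\oplus$).

### 2.2. Internal sets and lifts

All coordinate spaces are separable. We often suppress the index $n$. Then $o(1)$ denotes a quantity tending to $0$ along $\mathcal U$, uniformly in the remaining variables. An identity between internal maps holds up to $o(1)$ for their lifts, since one may choose a nearly worst case in each coordinate.

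Internal sets are closed. Finite products, finite unions and images under internal maps preserve internality. A supremum or infimum of a bounded internal real function over an internal set is internal.

Part (1) below is the usual criterion for definability in continuous logic [BBHU].

**Lemma 2.3.** *Let $\theta:S\to[0,C]$ be internal, with nonempty zero set $Z$.*

1. *$Z$ is internal if and only if for every $\varepsilon>0$ there is $\delta>0$ such that $\theta(x)<\delta$ implies $d(x,Z)<\varepsilon$.*
2. *If $S=S_0\times Y$ and $Z$ is the graph of a map on $S_0$, then that map is internal.*

*Proof.* (1) If $Z$ is internal then so is $d(\cdot,Z)$, and saturation gives $\delta$.

Conversely, let $\delta_j$ correspond to $\varepsilon=1/j$, and put $Z_n^k=\{x\in S_n:\theta_n(x)<1/k\}$. For each $k$, almost all $n$ have the following property: for every $j\le k$, each $x\in S_n$ with $\theta_n(x)<\delta_j/2$ is within $2/j$ of $Z_n^k$. Choose $k(n)\to\infty$ along $\mathcal U$ retaining this property. Then $[Z_n^{k(n)}]$ is a closed dense subset of $Z$.

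(2) Choose $\varphi_n(x)$ to minimize $\theta_n(x,\cdot)$ up to $o(1)$. ∎

Let $\Phi$ be an isometric isomorphism between ultraproducts of metric structures. If $\Phi$ is internal on $S$, then it is internal on the image of $S^k$ under any term with parameters.

Say that $\Phi$ *respects* $S$ if both $S$ and $\Phi[S]$ are internal. A *formula* will mean a function built from distances between terms with parameters, using finite sums and suprema or infima over respected sets. If $\theta$ is a formula, both $\theta$ and $\theta\circ\Phi^{-1}$ are internal. The criterion in Lemma 2.3(1) is preserved by isometries, so we obtain the following.

**Lemma 2.4.** *If the zero set of a formula in a respected set is internal, then it is respected.*

### 2.3. Expanders, codes and symmetric groups

We quote the following results. Their constants are absolute.

**Fact 2.5** (Hastings [Ha]). There are $d$ and $C$ such that every matrix algebra $M_m(\mathbb C)$ contains unitaries $u_1,\dots,u_d$ with $\|x-\tau(x)1\|_2^2\le C\sum_i\|[x,u_i]\|_2^2$ for all $x$.

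**Fact 2.6** (Expanders; see [Di]). There are $d$ and $\gamma>0$ such that every finite set $X$ has permutations $\sigma_1,\dots,\sigma_d$ with $\sum_i|\sigma_iA\triangle A|\ge\gamma\min(|A|,|X\setminus A|)$ for all $A\subseteq X$.

**Fact 2.7** (Gallager [Ga]). There is $\gamma>0$ such that for all large $m$ some subspace of $\mathbb F_2^m$ has dimension at least $m/2$, has minimum distance at least $\gamma m$, and is recognized by a circuit of size $O(m)$.

**Fact 2.8** (Dinur [Di, §9], using Ben-Sasson–Sudan [BS]). There are $c,q$ and $\gamma>0$ with the following property. Suppose a nonempty $C\subseteq\{0,1\}^m$ is recognized by a circuit of size $s\ge m$. Then there is a list of $O(s\log^cs)$ constraints, each on $q$ Boolean variables chosen from the inputs and some auxiliary variables, such that:

- every $x\in C$ extends to an assignment satisfying all the constraints;
- every extension of any input $x$ violates a proportion at least $\gamma\,d(x,C)$ of them, where $d$ is normalized Hamming distance.

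We also use the linearity test of [BLR], in its Fourier form [BCHKS]. Let $\chi_v(x)=(-1)^{\langle v,x\rangle}$. For $f:V_e\to\mathbb C$ with $|f|\le1$,
$$\mathbb E_{x,y}\,f(x)f(y)\overline{f(x\oplus y)}=\sum_v|\hat f(v)|^2\hat f(v).\tag{2.1}$$
If this is $1-o(1)$, then $\operatorname{Re}\hat f(v)=1-o(1)$ for some $v$, and so $\|f-\chi_v\|_2=o(1)$.

Finally, let $G=\prod_{\mathcal U}\mathrm{Sym}(X_n)$ with $|X_n|\to\infty$. It acts faithfully on the atomless probability algebra $\mathfrak A=\prod_{\mathcal U}\mathcal P(X_n)$. Every nonzero element of $\mathfrak A$ supports an involution in $G$. Any isomorphism between groups with this property, acting faithfully on complete Boolean algebras, is implemented by an isomorphism of the algebras [Fr, 384D].

Thus $\Phi$ in Theorem 1.3 induces an isomorphism $\mathfrak A\to\mathfrak A'$, also denoted $\Phi$. Since $G$ is transitive on elements of any given measure, its invariant probability measure is unique, so $\Phi$ preserves measure. The distance $d(g,1)$ is the measure of the support of $g$. Hence $\Phi$ is an isometric isomorphism of the two-sorted structures $(G,\mathfrak A)$ and $(G',\mathfrak A')$.

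## 3. Internal isomorphisms

In this section $\mathcal U$ is arbitrary. Stability results of this kind are already known: see [Fa, DT] for Boolean algebras and symmetric groups, and Alekseev–Thom [AT] for $R$. We include proofs of the forms we need.

**Proposition 3.1.** *If $\Phi:\mathfrak A\to\mathfrak A'$ is internal, then the conclusion of Theorem 1.3 holds.*

*Proof.* Let $\varphi:\mathcal P(X)\to\mathcal P(X')$ be a lift. For $x'\in X'$, let $f_{x'}(A)\in\mathbb F_2$ record whether $x'\in\varphi(A)$. By averaging, for all but $o(|X'|)$ points $x'$ the function $f=f_{x'}$ satisfies
$$f(A\triangle B)=f(A)+f(B),\qquad f(X\setminus A)=1+f(A),$$
$$f((A\cap B)\triangle C)+f(C)=f(A)f(B)$$
with probability $1-o(1)$, for independent uniform $A,B,C$.

By (2.1), $f$ agrees with probability $1-o(1)$ with a parity $A\mapsto|A\cap S|$. Every argument of $f$ above is uniformly distributed, so this parity passes the same tests. The second test gives $S\neq\emptyset$. If $|S|\ge2$, the bilinear form $|A\cap B\cap S|+|A\cap S||B\cap S|$ is nonzero, and the third test fails with probability at least $1/4$. Thus $S$ is a singleton $\{h(x')\}$. Extend $h$ arbitrarily to $X'$.

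Now $d(\varphi(A),h^{-1}A)=o(1)$ for at least two thirds of all $A$. Every set is a symmetric difference of two of these, so the estimate holds for all $A$.

Choose $B\subseteq X'$ containing half of each fiber of $h$, rounded down. Since $\Phi$ is onto, $B$ is $o(1)$-close to a union of fibers. Hence $h$ is injective outside $o(|X'|)$ points. Since $\Phi$ preserves measure, its range has measure $1-o(1)$. So $|X'|/|X|\to1$, and faithfulness of the action gives $\Phi(g)=h^{-1}gh$. ∎

The averaging arguments below follow [Ch, GH, DOT].

**Lemma 3.2.** *Let $e$ be a projection of finite trace in a semifinite von Neumann algebra, and let $H$ be a group of unitaries with $\|ueu^*-e\|_2\le\delta$ for all $u\in H$. Then some projection $p$ commutes with $H$ and satisfies $\|p-e\|_2\le2\delta$.*

*Proof.* Let $h$ be the element of least $2$-norm in the closed convex hull of the orbit of $e$. It is invariant and within $\delta$ of $e$. Its spectral projection $p=1_{[1/2,1]}(h)$ minimizes $\|h-q\|_2^2=\operatorname{Tr}h^2+\operatorname{Tr}q(1-2h)$ over projections $q$. ∎

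**Lemma 3.3.** *Let $\rho$ be a continuous representation of $U(m)$ in a von Neumann algebra with normal tracial state $\tau$. Suppose $|\tau\rho(u)-\operatorname{tr}u|\le\delta$ for all $u$, where $\operatorname{tr}$ is normalized. Then the isotypic projection of the standard representation has trace at least $1-27\delta$.*

*Proof.* The trace defines a probability distribution on weights $w\in\mathbb Z^m$. Call $w$ *bad* if it is not a standard basis vector $e_i$. For $A\subseteq\{1,\dots,m\}$, let $w(A)=\sum_{i\in A}w_i$.

Evaluate $\tau\rho$ at the diagonal unitary equal to $z$ on $A$ and $1$ elsewhere, and take Fourier coefficients in $z$. This gives
$$\Pr(w(A)\notin\{0,1\})\le2\delta,\qquad \Pr\Big(\sum_iw_i\ne1\Big)\le\delta.$$
A bad weight with sum $1$ has a positive and a negative coordinate. It therefore has $w(A)\notin\{0,1\}$ for at least a quarter of all $A$. So $\Pr(w\text{ is bad})\le9\delta$.

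In a nonstandard irreducible representation $K$, no nonzero vector of weight $e_1$ is killed by all raising operators. Hence
$$\dim K_{e_1}\le\sum_{i<j}\dim K_{e_1+e_i-e_j}.$$
The weights on the right are distinct and bad. Each is positive in the first coordinate and in at most one other. By symmetry under coordinate permutations, $m\dim K_{e_1}$ is at most twice the total multiplicity of bad weights. Thus bad weights account for at least a third of $K$, and the lemma follows. ∎

**Proposition 3.4.** *An isomorphism $\Phi:R^{\mathcal U}\to\prod_{\mathcal U}N_n$ that is internal on the unit ball has the form described in Corollary 1.5.*

*Proof.* Choose a lift $\varphi:U(R)\to U(N)$. By discretizing its argument we may assume it is Borel. Up to $o(1)$, it is multiplicative, trace-preserving, isometric and surjective. Let $A_k=M_{2^k}(\mathbb C)$ be an increasing generating sequence in $R$.

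Fix $k$, and let $\pi$ be the left regular representation of $U(A_k)$, acting on $L^2(U(A_k),L^2N)$. The isometry $(W\xi)(g)=\varphi(g)^*\xi$ satisfies
$$W^*\pi(u)W=\int\varphi(g)\varphi(u^{-1}g)^*\,dg=\varphi(u)+o(1)$$
in $2$-norm, uniformly in $k$. Identify $N$ with the corner of $B(L^2U(A_k))\bar\otimes N$ under $e=WW^*$, so that $\operatorname{Tr}e=1$. Then
$$\|\pi(u)e\pi(u)^*-e\|_2^2=2-2\|e\pi(u)e\|_2^2=o(1).\tag{3.1}$$

Lemma 3.2 gives a subrepresentation of $\pi$ that is $o(1)$-close to $\varphi$. By Lemma 3.3, after removing a projection of trace $o(1)$ it extends to a $*$-homomorphism on $A_k$. Compressing by $e$ gives a completely positive contraction $A_k\to N$ that is $o(1)$-close to $\varphi$ on unitaries.

Take a point-weak* cluster point as $k\to\infty$. We get a completely positive contraction $S$ on the C*-algebra $A=\overline{\bigcup A_k}$ with the same estimate. Adding $\tau(\cdot)(1-S(1))$ makes it unital.

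Dilate $S$ to a unital representation of $A$ in a semifinite factor $\mathcal N$ with $e\mathcal Ne=N$. By (3.1) and Lemma 3.2 again, we obtain a unital homomorphism $\theta:A\to Q=p\mathcal Np$, where $\|p-e\|_2=o(1)$, which is $o(1)$-close to $\varphi$. Since $A$ has a unique trace, $\theta$ extends normally to $R$. The estimate extends to $U(R)$ by density.

Put $P=\theta[R]$. Approximate surjectivity gives $\|u-E_Pu\|_2=o(1)$ for all $u\in U(Q)$. In the basic construction,
$$\|ue_Pu^*-e_P\|_2^2=2\|u-E_Pu\|_2^2 .$$
So there is a projection $f\in Q'\cap\langle Q,e_P\rangle$ that is $o(1)$-close to $e_P$. It is right multiplication by a projection $r\in P'\cap Q$. We have $\tau(r)=\operatorname{Tr}(fe_P)=1-o(1)$ and
$$[rQr:Pr]=\operatorname{Tr}(rf)=\tau(r)\operatorname{Tr}(f)=1+o(1).$$
An index below $2$ equals $1$ [Jo]. Thus $\theta'(x)=\theta(x)r$ is an isomorphism $R\to r\mathcal Nr$.

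The partial isometry $v$ in the polar decomposition of $er$ satisfies $\|v-e\|_2=o(1)$. Take $p_n=\theta'^{-1}(v^*v)$, $q_n=vv^*$ and $\alpha_n(x)=v\theta'(x)v^*$. ∎

**Remark 3.5.** Let $\alpha:R\to qRq$ be an isomorphism with $q\ne1$. No automorphism $\beta$ of $R$ satisfies $\sup_u\|\alpha(u)-\beta(u)\|_2<1$. Otherwise the element of least norm in the closed convex hull of the $\alpha(u)\beta(u)^*$ would be a nonzero intertwiner $x=qx$ with $x^*x$ scalar, contradicting finiteness. So the corners in Corollary 1.5 cannot be omitted.

## 4. An ultrafilter in the Cohen model

Let $W$ be a model of ZFC containing an ultrafilter $\mathcal U$, and let $W[G]$ be a Cohen extension. We consider two sequences of submeasures on the Boolean completion of the forcing.

- **(A)** Any number of Cohen reals is added, and $\psi_n(c)=1$ for all $c\ne0$.
- **(B)** One function $g\in\mathbb N^{\mathbb N}$ is added by finite partial functions, and $\psi_n(c)=\bar d\{u:c\wedge[\![\dot g(n)=u]\!]\ne0\}$.

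Call $Z\subseteq\mathbb N$ in $W[G]$ *null* if, for a name $\dot Z$ for it and some $q\in G$,
$$\lim_{\mathcal U}\psi_n(q\wedge[\![n\in\dot Z]\!])=0,$$
and *positive* otherwise. This does not depend on the name. For each condition $q$ we have $\psi_n(q)=1$ for large $n$. So the null sets form a proper ideal, whose dual filter contains $\mathcal U$.

In case (A), this filter is generated by $\mathcal U$. In case (B), the set $\{n:g(n)\le b(n)\}$ is null for every $b\in\mathbb N^{\mathbb N}\cap W$.

For a pair of sequences $p=(b,b')$, write $[p\notin y]=\{n:(b(n),b'(n))\notin y_n\}$.

**Lemma 4.1.** *Let $X$ be a positive set and $y$ a thin graph in $W[G]$. In $W$ there is a countable family $\mathcal C$ of thin graphs and internal functions such that, for $p,a\in W$:*

1. *if $p$ lies in no graph of $\mathcal C$ modulo $\mathcal U$, then $X\cap[p\notin y]$ is positive;*
2. *in case (B), if in addition $a\ne F(p)$ modulo $\mathcal U$ for every function $F\in\mathcal C$, then $X\cap[p\notin y]\cap\{n:\langle g(n),a(n)\rangle=1\}$ is positive.*

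*Proof.* Let $q_0\in G$ force that $\dot X$ is positive and that no $\dot y_n$ has an $r$-clique. These data are supported on countably many coordinates. In case (A), the rest of a condition does not affect the values of $\psi_n$ considered below. So in both cases we need only consider countably many $q\le q_0$.

For such $q$, put
$$c_n=q\wedge[\![n\in\dot X]\!],\qquad c_n(i,j)=c_n\wedge[\![(i,j)\notin\dot y_n]\!].$$
Then $\delta_q=\lim_{\mathcal U}\psi_n(c_n)>0$. Join $i$ and $j$ in a graph $z_n^q$ when
$$\psi_n(c_n(i,j))<\psi_n(c_n)/r^2 .$$
For any $r$ distinct vertices, the corresponding elements $c_n(i,j)$ have join $c_n$. By subadditivity, $z_n^q$ has no $r$-clique. Put every $z^q$ into $\mathcal C$. If $p$ lies in none of them, then $\lim_{\mathcal U}\psi_n(c_n(p(n)))\ge\delta_q/r^2$ for each $q$. This proves (1).

In case (B), let $Z_n(i,j)=\{u:c_n(i,j)\wedge[\![\dot g(n)=u]\!]\ne0\}$. For almost all $n$, this has upper density at least $\delta_q/(2r^2)$ for every non-edge $(i,j)$ of $z_n^q$. By Lemma 2.2 there are $\eta_q>0$ and $m_q\in\mathbb N$ such that all but $m_q$ values of $a$ satisfy
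$$\bar d\{u\in Z_n(i,j):\langle u,a\rangle=1\}>\eta_q.$$
List the exceptions by $m_q$ functions of $(i,j)$, and put these into $\mathcal C$. The left side above equals $\psi_n(c_n(i,j)\wedge[\![\langle\dot g(n),a\rangle=1]\!])$, which proves (2). ∎

*Proof of Theorem 1.2.* Let $W_\alpha$ be the extension of $L$ by the first $\alpha$ Cohen reals. It satisfies CH for $\alpha<\omega_2$. Let $S=\{\delta<\omega_2:\operatorname{cf}\delta=\omega_1\}$. We fix two objects in $L$.

First, $\diamondsuit$ gives stationary sets $E_\delta\subseteq\omega_1$ ($\delta\in S$) with pairwise countable intersections. They remain stationary in ccc extensions.

Second, $\diamondsuit(S)$ gives names for sets $\mathcal T_\delta\in W_\delta$ such that every $\mathcal T\subseteq(\mathbb N^{\mathbb N})^3$ in $W_{\omega_2}$ satisfies $\mathcal T\cap W_\delta=\mathcal T_\delta$ for stationarily many $\delta\in S$. Indeed, a name for $\mathcal T$ is specified by attaching a countable antichain to each of the $\aleph_2$ nice names for triples. It is therefore coded by a subset of $\omega_2$.

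We recursively choose names for increasing ultrafilters $\mathcal U_\alpha\in W_\alpha$. At some stages $\delta\in S$ we also choose in $W_{\delta+1}$ a sequence of pairs $p_\xi^\delta$, defined for all but countably many $\xi\in E_\delta$. We maintain the following requirement.

> $(*)$ If $\delta<\alpha$ and $y\in W_\alpha$ is thin, then $[p_\xi^\delta\notin y]\in\mathcal U_\alpha$ for all but nonstationarily many $\xi\in E_\delta$.

Choose $\mathcal U_0$ arbitrarily. At limits of uncountable cofinality take unions. No new reals appear there, so $(*)$ persists.

At any other stage $\alpha$ we begin with a filter $\mathcal F$. If $\alpha=\beta+1$, it is the filter of case (B) over $\mathcal U_\beta$. If $\operatorname{cf}\alpha=\omega$, it is generated by the earlier ultrafilters. For every sequence already chosen we have:

> $(\dagger)$ If $X\in W_\alpha$ is $\mathcal F$-positive and $y\in W_\alpha$ is thin, then $X\cap[p_\xi^\delta\notin y]$ is $\mathcal F$-positive for all but nonstationarily many $\xi\in E_\delta$.

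At successors this follows from $(*)$ and Lemma 4.1(1). At a limit, choose $\alpha_m>\delta$ increasing to $\alpha$. Apply case (A) over each $W_{\alpha_m}$, and intersect countably many clubs.

Work in $W_\alpha$. At most $\aleph_1$ sets $E_\delta$ have $\delta<\alpha$, so we can make them disjoint by removing a countable set from each. Enumerate the subsets of $\mathbb N$ as $X_\zeta$ and the thin graphs as $y^\zeta$, for $\zeta<\omega_1$. We build a continuous increasing sequence of countable families $\mathcal X_\xi$ of $\mathcal F$-positive sets, closed under finite intersections, starting from $\{\mathbb N\}$. Step $\xi$ has three parts.

1. Suppose $\xi\in E_\delta$ and $p^\delta_\xi$ was chosen at an earlier stage. Add all the sets $[p_\xi^\delta\notin y^\zeta]$, $\zeta<\xi$, provided all finite intersections remain positive.

2. Suppose $\alpha=\delta+1$, $\xi\in E_\delta$, and $\mathcal T_\delta$ is wild modulo $\mathcal U_\delta$ in $W_\delta$. Apply Lemma 4.1 to each $X\in\mathcal X_\xi$ and each finite union of the $y^\zeta$, $\zeta<\xi$. By the ccc, the resulting families lie in one countable family in $W_\delta$. Use wildness to choose $(b,b',a)\in\mathcal T_\delta$ avoiding that family. Set $p_\xi^\delta=(b,b')$. By Lemma 4.1(2), we can add all $[p_\xi^\delta\notin y^\zeta]$, $\zeta<\xi$, together with $\{n:\langle g_\delta(n),a(n)\rangle=1\}$. Here $g_\delta$ is the new Cohen function.

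3. Add $X_\xi$ or its complement, preserving positivity.

By disjointness, at most one sequence is treated at each step. The union of the families is an ultrafilter $\mathcal U_\alpha\supseteq\mathcal F$.

For club many $\xi$, we have $\mathcal X_\xi\subseteq\{X_\zeta:\zeta<\xi\}$, and $\{y^\zeta:\zeta<\xi\}$ is closed under finite unions. By $(\dagger)$ and a diagonal intersection, the proviso in part 1 holds for all but nonstationarily many $\xi\in E_\delta$. So $(*)$ holds for the old sequences. It holds for the new one by construction.

Let $\mathcal U=\mathcal U_{\omega_2}$. Let $\mathcal T$ be wild, and identify it with the set of its representatives. A countable family of thin graphs and internal functions is coded by a real. Closing off under witnesses, we find that $\mathcal T\cap W_\delta$ is wild in $W_\delta$ for all $\delta\in S$ in a club. Choose such a $\delta$ with $\mathcal T\cap W_\delta=\mathcal T_\delta$, and put $u=[g_\delta]$.

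All the pairs $p_\xi^\delta$ lie below $u$, and they come from triples in $\mathcal T$ with $\langle u,a\rangle=1$. By $(*)$, no thin graph contains them all. Hence $\mathcal U$ is decoding. ∎

## 5. Lifts on hyperfinite sets

From now on $\mathcal U$ is decoding. Hyperfinite sets carry the standard part of normalized counting measure.

**Proposition 5.1.** *Let $d,e\in{}^*\mathbb N$, and let $f:V_d\to V_e$ be additive. If $b\mapsto\langle u,f(b)\rangle$ is internal for every $u$, then $f$ is internal.*

*Proof.* We use the following diagonalization twice.

**Claim.** *Let $\Omega$ be hyperfinite, and let $\Omega_0\supseteq\Omega_1\supseteq\cdots$ be internal subsets of positive measure. Let $v:\Omega\to{}^*\mathbb N$ be such that each $\langle u,v(\cdot)\rangle$ is internal. Suppose that on $\bigcap\Omega_r$ the graph of $v$ is covered by internal functions $F^k$ ($k\in\mathbb N$). Then there are $k$ and an internal $B$, meeting each $\Omega_r$ in positive measure, with this property: for every $u$ there is $r$ such that $\langle u,v\rangle=\langle u,F^k\rangle$ almost everywhere on $B\cap\Omega_r$.*

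Suppose not, and start with $B_0=\Omega$. We can successively choose $u_k$ so that the internal set
$$B_{k+1}=\{\omega\in B_k:\langle u_k,v(\omega)\rangle\ne\langle u_k,F^k(\omega)\rangle\}$$
meets each $\Omega_r$ in positive measure. Saturation gives a point of $\bigcap_k(B_k\cap\Omega_k)$. At this point $v$ differs from every $F^k$, a contradiction. This proves the claim.

For each $u$, the pairs with $\langle u,f(b\oplus b')\rangle=1$ form an internal bipartite graph. Since $\mathcal U$ is decoding, the set of triples $(b,b',f(b\oplus b'))$ is not wild. So there are increasing thin graphs $y^r$ such that $v(b,b')=f(b\oplus b')$ is covered by countably many internal functions on $\bigcap\Omega_r$, where $\Omega_r=V_d^2\setminus y^r$. If $y^r$ has no $s$-clique, sampling $s$ points shows that $\Omega_r$ has measure at least $s^{-2}$.

Define $f^*:V_e\to V_d$ by $\langle f^*(u),b\rangle=\langle u,f(b)\rangle$. The claim gives $B$ and $F$ such that, for each $u$, there is $r$ with
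$$\langle f^*(u),b\oplus b'\rangle=\langle u,F(b,b')\rangle\quad\text{a.e. on }B\cap\Omega_r.$$
For each $r$, Lemma 2.2 confines the solutions to a list of standard finite length which depends internally on $u$. Hence the entire graph of $f^*$ is covered by countably many internal functions.

Now apply the claim to $v=f^*$, with $\Omega=\Omega_r=V_e$. This is allowed because $\langle b,f^*(u)\rangle=\langle u,f(b)\rangle$ is internal in $u$. We get an internal $F'$ and an internal $B'$ of positive measure such that, for every $b$,
$$\langle u,f(b)\rangle=\langle F'(u),b\rangle\quad\text{for a.e. }u\in B'.$$

By Lemma 2.2, only finitely many $a\in V_e$ are orthogonal to almost all of $B'$. Choose $u_1,\dots,u_s$ separating these vectors. Then $a=f(b)$ holds exactly when
$$\langle u,a\rangle=\langle F'(u),b\rangle\ \text{ a.e. on }B'\qquad\text{and}\qquad\langle u_i,a\rangle=\langle u_i,f(b)\rangle\ \text{ for }i\le s .$$
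So the graph of $f$ is a $\Pi$-set, and $f$ is internal. ∎

Let $\Phi$ be an isomorphism of tracial ultraproducts, or of the structures $(G,\mathfrak A)$ from Section 2.3.

**Lemma 5.2.** *Let $\iota$ be an internal isomorphism of $V_e$ onto a uniformly discrete group $S$, whose operation is multiplication or symmetric difference. If $\Phi$ respects $\iota[\{v:\langle u,v\rangle=0\}]$ for every $u\in V_e$, then $\Phi$ is internal on $S$.*

*Proof.* Taking $u=0$ shows that $\Phi[S]$ is internal. It is uniformly discrete, so by separability it is a classical ultraproduct of countable sets. Its group operation is internal, which makes it an internal $\mathbb F_2$-space.

The map $f=\iota^{-1}\Phi^{-1}$ is additive, and each $\langle u,f(\cdot)\rangle$ is internal. By Proposition 5.1, $f$ is internal on every hyperfinite subspace. Since $f$ is injective, these subspaces have dimension at most $e$. So $\Phi[S]$ is itself hyperfinite, and $f$ is internal. ∎

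### 5.1. Factors

Fix an isomorphism $\Phi:\prod_{\mathcal U}M_n\to\prod_{\mathcal U}N_n$, where all coordinates are separable II₁ factors. The use of spectral gap to define subalgebras in the next proof is standard [Go].

**Lemma 5.3.** *Let $\lambda_n:V_{e_n}\to U(M_n)$ be homomorphisms with $\tau(\lambda_n(v))=0$ for $v\ne0$. Then $\Phi$ is internal on $[\lambda_n[V_{e_n}]]$.*

*Proof.* Put $m=2^e$. Such a representation corresponds to a partition of unity into $m$ projections of equal trace. So we may write $M=M_m(\mathbb C)\otimes M_m(\mathbb C)\otimes P$, with $\lambda(v)$ the diagonal matrix $\chi_v$ in the first factor $B$. We apply Lemma 2.4 repeatedly.

By Fact 2.5, tensored with the identity, the ball of $[B'\cap M]$ is the zero set of $\sum_i\|[x,u_i]\|_2$. Hence it is respected.

The expectation onto $B$ is obtained by averaging over $U(B'\cap M)$. So the ball of $[B]$ is the zero set of $\sup_y\|[x,y]\|_2$, with $y$ ranging over the preceding ball. It too is respected.

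Let $D\subseteq B$ be the diagonal, and let $w=\sum_z e_{zz}\otimes\chi_z$. For $x\in B$ we have $\|[x,w]\|_2^2=2\|x-E_Dx\|_2^2$. Thus the ball of $[D]$ is respected.

There are permutation matrices $s,t$ in $M_m(\mathbb C)\otimes M_m(\mathbb C)$ which conjugate the function $f(x)\in D$ to $f(y)$ and to $f(x\oplus y)$, respectively. By (2.1), the zero set of
$$\|f^*f-1\|_2+\|tft^*-f\,sfs^*\|_2$$
in the ball of $[D]$ is exactly $[\lambda[V_e]]$. So this group is respected.

Finally, the matrix of translation by $u$ commutes with $\chi_v$ when $\langle u,v\rangle=0$, and anticommutes otherwise. Each of the subgroups in Lemma 5.2 is therefore respected, and that lemma applies. ∎

**Proposition 5.4.** *If each $M_n$ is McDuff, then $\Phi$ is internal on every hyperfinite subset of the unit ball.*

*Proof.* Every contraction is an average of two unitaries, so it suffices to treat hyperfinite sets of unitaries. Enumerate a coordinate of the set, with repetitions, as $(a_v)_{v\in V}$, where $V=V_e$ has size $m$. After an $o(1)$ perturbation, we may assume that $M=P\bar\otimes R$ and that all $a_v$ lie in $U(P)$.

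Choose $\ell$ with $m/\ell=o(1)$, and let $\Omega=V^\ell\times\{1,\dots,\ell\}$. For $\omega=(x,j)$, define
$$p(\omega)=a_{x_1}\cdots a_{x_{j-1}},\qquad r(\omega)=a_{x_{j+1}}\cdots a_{x_\ell},\qquad w(\omega)=a_{x_1}\cdots a_{x_\ell}.$$

Fix $v$. Choose $(x,j)$ uniformly and replace $x_j$ by $v$. The resulting word has density $z\mapsto m|\{j:z_j=v\}|/\ell$ relative to the uniform distribution. This density has mean $1$ and variance at most $m/\ell$. So the two distributions differ by $o(1)$ in total variation. Matching fibers gives a permutation $\sigma_v$ of $\Omega$ such that
$$w(\sigma_v\omega)=p(\omega)\,a_v\,r(\omega)\tag{5.1}$$
outside a proportion $o(1)$ of $\Omega$.

On $\Xi=\Omega^V\times V$, define permutations
$$\lambda_v((\omega_t)_t,z)=((\omega_{t\oplus v})_t,z\oplus v),\qquad s((\omega_t)_t,z)=((\sigma_t\omega_t)_t,z).$$
Then $\lambda_vs\lambda_v$ acts on the coordinate $\omega_0$ by $\sigma_v$.

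Embed $M_{|\Xi|}(\mathbb C)$ unitally in $R$, and view $s$ and the $\lambda_v$ as permutation matrices. View $p,r,w$ as diagonal unitaries in $P\otimes M_{|\Xi|}(\mathbb C)$ through the coordinate $\omega_0$. Equation (5.1) becomes
$$\big\|a_v-p^*(\lambda_vs\lambda_v)^*\,w\,(\lambda_vs\lambda_v)\,r^*\big\|_2=o(1).$$

Thus our hyperfinite set is the image of $[\{\lambda_v:v\in V\}]$ under a single word with parameters $p,r,s,w$. The action $v\mapsto\lambda_v$ is free, so Lemma 5.3 applies. ∎

### 5.2. Symmetric groups

Fix $\Phi$ as in Theorem 1.3. Write $X$ for a coordinate of the domain and $k=|X|$. Let $c$ be as in Fact 2.8, and fix an integer $t>c$. Put
$$\ell=\lfloor\tfrac12\log_2k\rfloor,\qquad m=\lfloor k/\ell^t\rfloor .$$
Deleting $o(k)$ points, we may assume $X=Y_0\times\{1,\dots,\ell\}^t$ with $|Y_0|=m$. For a decomposition $X=Y\times Z$, let $\mathfrak A(Y)$ be the internal algebra of sets $A\times Z$.

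**Lemma 5.5.** *If $X=Y\times Z$ and $|Y|\le m$, then $\Phi$ is internal on $\mathfrak A(Y)$.*

*Proof.* We may assume $|Y|\to\infty$. Let $C\subseteq\mathbb F_2^Y$ be a code from Fact 2.7, and let $C_0$ be the kernel of a linear functional on $C$. We show that $\Phi$ respects $[\{A\times Z:A\in C_0\}]$.

The set $C_0$ has a circuit of size $O(|Y|)$. So Fact 2.8 gives a list of $o(k)$ constraints for it. Assign a constraint to each $x\in X$, using all constraints equally often up to a difference of one.

Label the points of $X\times\{0,\dots,q\}$ by variables. The point $(x,0)$ receives the input variable indexed by the $Y$-coordinate of $x$. For $i\ge1$, the point $(x,i)$ receives the $i$th variable of the constraint assigned to $x$. Apply Fact 2.6 within each class of equally labelled points. This gives $d$ permutations of $X\times\{0,\dots,q\}$.

A tuple $(A_0,\dots,A_q)$ of subsets of $X$ is a Boolean function on this set. Count the changes in its value under the $d$ permutations, and add the number of $x$ at which it violates the assigned constraint. Let $\theta(A_0,\dots,A_q)$ be this total divided by $k$.

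This function is a formula. Indeed, each of the $d$ permutations consists of $(q+1)^2$ partial injections of $X$. Each of those is the restriction of a permutation of $X$ to a set, and both can be used as parameters. There are also only $2^{2^q}$ possible constraint predicates, and the sets on which they occur are further parameters.

If $A_0=A\times Z$ with $A\in C_0$, a satisfying assignment gives $A_1,\dots,A_q$ with $\theta=0$. Conversely, suppose $\theta=o(1)$. By expansion, changing $o(k)$ values makes the function constant on every label class. The resulting assignment violates a proportion $o(1)$ of the constraints. By Fact 2.8, $A_0$ is $o(1)$-close to $A\times Z$ for some $A\in C_0$. So the set in question is the zero set of $\inf_{A_1,\dots,A_q}\theta$, and Lemma 2.4 shows that it is respected.

The code is uniformly discrete. Lemma 5.2 therefore shows that $\Phi$ is internal on $[\{A\times Z:A\in C\}]$.

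The code projects onto $\mathbb F_2^I$ for some $I\subseteq Y$ with $|I|\ge|Y|/2$. Intersecting with the parameter $I\times Z$, we see that $\Phi$ is internal on the part of $\mathfrak A(Y)$ below $I\times Z$. Two translates of $I$ by permutations cover $Y$, which completes the proof. ∎

*Proof of Theorem 1.3.* For $i\le t$, write $X=Y_i\times Z_i$, where
$$Y_i=Y_0\times\{1,\dots,\ell\}^i,\qquad Z_i=\{1,\dots,\ell\}^{t-i}.$$
By Lemma 5.5, $\Phi$ is internal on $\mathfrak A(Y_0)$ and on every $\mathfrak A(Z_i)$. We show by induction that it is internal on every $\mathfrak A(Y_i)$.

Suppose this holds for some $i<t$. Put $\mathfrak B=\mathfrak A(Y_i)\cup\mathfrak A(Z_i)$ and $H=[\mathrm{Sym}(Y_i)\times\mathrm{id}]$. The group $H$ preserves $\mathfrak B$.

An element of $G$ fixing every member of $\mathfrak B$ is the identity. Indeed, if it changes one of the two coordinates on a proportion $\delta$ of $X$, it moves a random set depending on that coordinate by expected distance $\delta/2$. Hence the graph of $\Phi{\restriction}H$ is the zero set of the internal function
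$$(h,g')\longmapsto\sup_{A\in\mathfrak B}d\big(g'\Phi(A),\Phi(hA)\big)$$
on $H\times G'$. By Lemma 2.3(2), $\Phi$ is internal on $H$.

Identify subsets of $Y_{i+1}$ with functions $Y_i\to\{0,1\}^\ell$. Fix such a function $p$ whose fibers have sizes differing by at most one, and let $A^*\in\mathfrak A(Y_{i+1})$ be the corresponding set.

The empirical distribution of a random function has expected $\ell^1$-distance at most $(2^\ell/|Y_i|)^{1/2}=o(1)$ from the uniform distribution. So at least two thirds of all functions agree, outside $o(|Y_i|)$ points, with $p\circ\pi$ for some permutation $\pi$. Every function is a sum of two of these. Thus
$$\mathfrak A(Y_{i+1})=\{hA^*\triangle h'A^*:h,h'\in H\},$$
and $\Phi$ is internal on this set.

Since $Y_t=X$, the map $\Phi$ is internal on $\mathfrak A$. Proposition 3.1 finishes the proof. ∎

## 6. Coherent families

Enumerate a dense subset of each coordinate space. For $\xi\in\mathbb N^{\mathbb N}$, the first $\xi(n)$ points of the $n$th space determine a hyperfinite stratum, and these strata cover the ultraproduct. Proposition 5.4 gives a lift on each stratum. Any two of these lifts agree up to $o(1)$ on their common domain. It remains to amalgamate them.

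**Lemma 6.1.** *Let $P,Q\subseteq{}^*\mathbb N$ be disjoint. If $P\cap[0,x]$ and $Q\cap[0,x]$ are $\Pi$-sets for every $x$, then an internal set contains $Q$ and misses $P$.*

*Proof.* For each $x$, the two bounded parts are separated by an internal set. So their product is contained in a thin graph. Since $\mathcal U$ is decoding, $P\times Q\times{}^*\mathbb N$ is not wild. As ${}^*\mathbb N$ is uncountable, it follows that $P\times Q$ is covered by an increasing sequence of thin graphs.

By saturation, each bounded part of $P\times Q$ lies in one of these graphs. Countable subsets of ${}^*\mathbb N$ are bounded, so a single graph $y$ contains all of $P\times Q$.

Choose a maximal $y$-clique within $P$. It is finite, so its set of common neighbors is internal. That set contains $Q$, and it misses $P$ by maximality. ∎

**Theorem 6.2.** *Let $\Phi:X\to Y$ be a map between $\mathcal U$-ultraproducts of uniformly bounded separable metric spaces. If $\Phi$ is internal on every hyperfinite set, then it is internal.*

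*Proof.* Enumerations of dense subsets of $X_n\times Y_n$ induce an internal surjection $\pi:{}^*\mathbb N\to X\times Y$. Let
$$Q=\pi^{-1}[\{(x,y):\Phi(x)=y\}],\qquad P_k=\pi^{-1}[\{(x,y):d(\Phi(x),y)\ge1/k\}].$$
By hypothesis, their bounded parts are $\Pi$-sets. Lemma 6.1 gives internal sets $B^k\supseteq Q$ disjoint from $P_k$. We may take their coordinates $B_n^k$ to be decreasing in $k$.

For each $k$ and almost all $n$, the first projection of $\pi_n[B_n^k]$ is $1/k$-dense in $X_n$. Choose $k(n)\to\infty$ along $\mathcal U$ retaining this property. The internal set $[\pi_n[B_n^{k(n)}]]$ is contained in the graph of $\Phi$ and projects onto $X$. So it equals the graph. ∎

*Proof of Theorem 1.4 and Corollary 1.5.* Proposition 5.4 and Theorem 6.2 give Theorem 1.4. Proposition 3.4 then gives the isomorphisms $\alpha_n$ in the corollary. Every amplification of $R$ is isomorphic to $R$, so $N_n\simeq R$ for almost all $n$. ∎

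**Remark 6.3.** For general McDuff factors, we have not shown that the lifts in Theorem 1.4 can be chosen to be isomorphisms between corners. Nor does our argument settle the automorphism problem for tracial ultraproducts of matrix algebras, since Proposition 5.4 requires arbitrarily large commuting matrix algebras.
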